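\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\title{Albert Algebras over Regular Local Rings and Generically Trivial Torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\Isom}{\mathbf{Isom}}
\newcommand{\Sim}{\mathbf{Sim}}
\newcommand{\bGL}{\mathbf{GL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\begin{abstract}
We prove that an Albert algebra over a regular local ring in which $6$ is invertible is determined by its generic fibre, and that the same holds for its isotopy class and for its cubic norm. This establishes the Grothendieck--Serre conjecture over such rings for all groups of type $\mathrm F_4$, and for the groups of type $\mathrm E_6$ attached to Albert algebras. The ring may be ramified and of any dimension, and the groups may be anisotropic.

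We first show that a generically trivial torsor acquires points over finite \'etale extensions of degrees prime to $2$ and to $3$. We then show that, for the groups in question and over any local ring, two such points force the torsor to be trivial. The second step rests on a degree reduction for cubic norms and on a Cayley transform that moves cubic subfields inside an Albert division algebra.
\end{abstract}
\maketitle

\section{Introduction}
The Albert algebras over a commutative ring are the forms of the split exceptional Jordan algebra of rank $27$. They correspond to the group schemes of type $\mathrm F_4$, and their cubic norms give rise to group schemes of type $\mathrm E_6$. In \cite{Als}, Alsaody showed that several uniqueness theorems for Albert algebras over fields break down over rings. For instance, the isotopes of an Albert algebra with norm $N$ are its twists by the torsor
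\[\xymatrix@R-10pt{\mathrm E_6\ar[d]^{\mathrm F_4}\\ \mathbf S_N}\]
over the sphere $N=1$, and this torsor is non-trivial even in the split case. The obstructions found there are homotopy groups, and so are global in nature. This raises the question of whether, over a regular base, \emph{every} difference between two Albert algebras with the same generic fibre is global.

The question is an instance of the conjecture of Grothendieck and Serre, which predicts that a generically trivial torsor under a reductive group over a regular local ring $R$ is trivial; see the survey \cite{Ce}. The conjecture was proved by Fedorov and Panin \cite{FP,Pa} when $R$ contains a field, and recently by Liu \cite{Liu} when $R$ is unramified. Earlier results for $\mathrm F_4$, over rings containing a field, are in \cite{Ch,PS}. Much less is available when $R$ is ramified, that is, when the residue characteristic is a non-zero element of the square of the maximal ideal. The conjecture is then known for tori, in dimension one and for henselian rings (see \cite{Ce}), and for quasi-split groups in dimension two \cite{Guo}. Tursunbaev \cite{Tu} has treated quadratic forms when $2$ is invertible. None of these results covers an anisotropic exceptional group over a general ramified ring.

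Our main result, Theorem \ref{Tmain}, is the following. \emph{Let $R$ be any regular local ring in which $6$ is invertible, and let $A$ be any Albert $R$-algebra, with norm $N$. Then the Grothendieck--Serre conjecture holds for the automorphism group of $A$, and for the groups of isometries and of similarities of $N$.} In particular it holds for every $R$-group of type $\mathrm F_4$.

We now outline the proof. The known approach to unramified rings fibres $\Spec(R)$ into smooth curves, which is in general impossible for a ramified ring. Instead, we replace generic triviality by a weaker condition that can be lifted to an unramified ring: the existence of points over finite \'etale extensions of coprime degrees. The lifted torsor need not be generically trivial for any obvious reason. All one knows is that its generic fibre, which lives over a field of characteristic zero, has a zero-cycle of degree one.

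We are thus led to Serre's question \cite{Se} of whether such a torsor is trivial. For $\mathrm F_4$ this is delicate because of the Albert division algebras: as explained in \cite{GH}, a theorem of Rost \cite{Ro} makes it equivalent to the classification of Albert algebras by their cohomological invariants. The positive answers in \cite{BL,Bl} do not cover this case, so we give a full proof of the statement we need. In Section \ref{S2} we consider two division algebras with a common cubic subfield. From an isomorphism over an extension of degree $n$ prime to $3$ we produce one over an extension of degree at most $n/2$. The argument is modelled on Springer's proof of his theorem on odd degree extensions, but is applied to the graph of the isomorphism. It requires two quadratic forms over the subfield to be isometric, and in Section \ref{S3} we arrange this by a Cayley transform.

In Section \ref{S4} we construct the \'etale extensions, by applying residual intersections to an alteration. The use of alterations in this context goes back to Panin and Pimenov \cite{PP}, and residual intersections are a classical way of moving cycles (see \cite{KV}). The same induction on the dimension of the closed fibre is used in \cite[Theorem 3.1]{Laz} for morphisms of negative virtual dimension. We claim no originality for the method of that section. Section \ref{S5} puts the pieces together. Ramified rings of residue characteristic $2$ or $3$ are not covered; see Remark \ref{Rscope}.

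\subsection{Preliminaries on Albert Algebras}
We use the conventions of \cite{Als,GPR}. An Albert algebra $A$ has a norm $N$, an adjoint $x\mapsto x^\sharp$ with polarisation $\times$, a bilinear trace $T$, and a quadratic trace $S_A(x)=T(x^\sharp,1)$. A linear bijection of Albert algebras that preserves the norm and the unity is an isomorphism. The isotope $A^{(p)}$ has unity $p^{-1}$ and norm $N(p)N$, so two Albert algebras over a local ring are isotopic if and only if their norms are similar. We consider the three reductive group schemes
\begin{equation}\label{groups}
\Aut(A)\subset\Isom(N)\subset\Sim(N).
\end{equation}
The first is of type $\mathrm F_4$, the second is simply connected of type $\mathrm E_6$, and the third is the group $(\mathbb G_{\mathrm m}\times\Isom(N))/\mu_3$ of norm similarities. Every group of type $\mathrm F_4$ is of the form $\Aut(A)$.

Let $F$ be a field of characteristic zero. An Albert $F$-algebra is either reduced, that is, of the form $H_3(C,\Gamma)$ for an octonion algebra $C$, or a division algebra, in which case $N$ is anisotropic. We will use the following facts; see \cite[\S\S37--40]{KMRT}, \cite{SV} and \cite{P}.

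\smallskip\noindent\textbf{(A1)} To $A$ are attached Pfister forms $f_3(A)$ and $f_5(A)$, of dimensions $8$ and $32$, and a class $g_3(A)\in H^3(F,\Z/3)$, all compatible with field extensions. If $A=H_3(C,\Gamma)$, then $f_3(A)$ is the norm of $C$. The form $S_A$ determines $f_3(A)$ and $f_5(A)$, and in the Witt ring
\[S_A=S_0+f_3(A)-f_5(A),\qquad\text{where } S_0(x,y,z)=xy+yz+zx.\]
The invariants $f_3$ and $g_3$ depend only on the isotopy class, and $g_3(A)=0$ if and only if $A$ is reduced. Hence division algebras stay division over extensions of degree prime to $3$.

\smallskip\noindent\textbf{(A2)} Two reduced Albert algebras are isomorphic if their quadratic traces are isometric. They have isometric norms if they have the same invariant $f_3$.

\smallskip\noindent\textbf{(A3)} Let $A$ be a division algebra. Its proper subalgebras have dimension $1$, $3$ or $9$, and any two elements lie in a subalgebra of dimension $9$. Such a subalgebra consists of the symmetric elements $H(B,\tau)$ of a degree $3$ algebra $B$ with unitary involution, whose centre $Z(B)$ is quadratic \'etale. Then $A$ is a Tits construction $J(B,\tau,u,\mu)=H(B,\tau)\oplus B$, with norm
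\[N(a,z)=\Nrd(a)+\Tr_{Z(B)/F}(\mu\Nrd(z))-\Trd(a\,zu\tau(z)),\]
and one may take $\Nrd(u)=1=\mu\tau(\mu)$. A Tits construction with $\mu=1$ is reduced. If $Z(B)$ is split, then $H(B,\tau)=D^+$ for a central simple algebra $D$, and $A$ is a first Tits construction $D\oplus D\oplus D$. In that case the inner automorphisms of $D$ extend diagonally to $A$.

\smallskip\noindent\textbf{(A4)} Let $A$ and $A'$ be division algebras with the same invariants $f_3$, $f_5$ and $g_3$. Then every isomorphism from a $9$-dimensional subalgebra of $A$ onto one of $A'$ extends to an isomorphism $A\to A'$. This combines the classification theorem and the Skolem--Noether theorem of Parimala, Sridharan and Thakur \cite{PST} with their analogues for first Tits constructions; see \cite[\S40]{KMRT}.

\subsection{Preliminaries on Torsors}
Torsors are taken in the fppf topology. The following results will be quoted.

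\smallskip\noindent\textbf{(T1)} Over a local ring of a smooth $\Z$-scheme, every generically trivial torsor under a reductive group scheme is trivial \cite[\S1]{Liu}.

\smallskip\noindent\textbf{(T2)} An isotrivial reductive group scheme $G$ is a fibrewise dense open subscheme of a smooth projective scheme $\overline G$ to which the translation actions extend \cite[Theorem 1.2]{Na}. Over a local ring, the groups \eqref{groups} and their torsors are isotrivial \cite[XXIV.4.1]{SGA3}. By finite \'etale descent, such a torsor $E$ is therefore a fibrewise dense open subscheme of the smooth projective scheme $E\wedge^G\overline G$.

\smallskip\noindent\textbf{(T3)} Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$ \cite{Po}.

\smallskip\noindent\textbf{(T4)} Let $\ell$ be a prime, and let $Y$ be an integral separated scheme of finite type over $\Z[1/\ell]$. Then there is a projective, surjective, generically finite morphism $Z\to Y$ of degree prime to $\ell$, with $Z$ regular and integral. This is Gabber's theorem \cite[Theorems 2.1 and 2.4]{IT}.

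\smallskip\noindent\textbf{(T5)} Let $\nu:G\to\mathbb G_{\mathrm m}$ be a character of a connected reductive group over a field $F$ of characteristic zero, and let $F'/F$ be finite. If $g\in G(F')$ is R-equivalent to $1$, then $N_{F'/F}(\nu(g))\in\nu(G(F))$. This is the norm principle of Gille and Merkurjev \cite{Gi,Me}.

\section{Cubic Subfields and Degree Reduction}\label{S2}
In this section and the next, $F$ is a field of characteristic zero and $L/F$ is a cubic field extension.

\subsection{Quadratic Forms Attached to a Cubic Subfield}
An element $e\neq0$ of an Albert algebra has \emph{rank one} if $e^\sharp=0$. The quadratic form $x\mapsto T(x^\sharp,e)$ then has rank $10$, and we denote its non-degenerate part by $q_e$. This form is the derivative of $N$ in the direction $e$. Hence a linear bijection $\psi$ with $N'\circ\psi=cN$ preserves rank one elements and satisfies $q_{\psi(e)}\simeq c\,q_e$.

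\begin{Lma}\label{Lrank}
If $e$ and $y$ have rank one and $T(e,y)\neq0$, then $q_e\simeq T(e,y)\,q_y$. If $e$ is a primitive idempotent of $A$, then $q_e$ is similar to $\mathbb H\perp f_3(A)$, where $\mathbb H$ is the hyperbolic plane.
\end{Lma}

\begin{proof}
The identity $(x\times e)^\sharp+x^\sharp\times e^\sharp=T(x^\sharp,e)e+T(x,e^\sharp)x$ gives
\[T((x\times e)^\sharp,y)=T(e,y)\,T(x^\sharp,e).\]
Thus $T(e,y)q_e$ is a subform of $q_y$, and both have dimension $10$. For the second claim, write $A=H_3(C,\Gamma)$. The claim is clear for the diagonal idempotents, and since $T(e,1)=1$, one of these can be taken as $y$.
\end{proof}

By a \emph{pair} $(A,\iota)$ we mean an Albert $F$-algebra with an embedding $\iota:L\to A$. Identify $L$ with its image and set $V=L^\perp$. We recall the Springer decomposition \cite[\S38]{KMRT}. The rule $a\cdot v=-a\times v$ makes $V$ an $8$-dimensional $L$-space, and the $L$-component of $v^\sharp$ is $-Q_\iota(v)$ for a non-degenerate quadratic form $Q_\iota:V\to L$. For $a\in L$ and $v\in V$, the $L$-component of $(a+v)^\sharp$ is $a^\sharp-Q_\iota(v)$. In particular
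\begin{equation}\label{trace}
S_A\simeq S_L\perp-\Tr_{L/F}(Q_\iota).
\end{equation}
Over an algebraic closure $\overline F$, the algebra $L$ becomes the diagonal of $H_3(C)$, and $Q_\iota$ takes an element of $V$ to the norms of its three entries.

View $L\otimes L$ as an algebra over the second factor, and let $e\in L\otimes L$ be the idempotent with $T(a\otimes1,e)=a$ for all $a\in L$. Then $\iota(e)$ is a primitive idempotent of $A_L=A\otimes L$, and we set $q_\iota=q_{\iota(e)}$. The map $v\mapsto e\cdot v$ identifies $V$ with $e\cdot(V\otimes L)$, and
\begin{equation}\label{split}
q_\iota\simeq\mathfrak n\perp-Q_\iota,
\end{equation}
where the binary form $\mathfrak n$ comes from $L\otimes L$ and does not depend on the pair.

\begin{Lma}\label{Lscalar}
Let $(A,\iota)$ and $(A',\iota')$ be pairs with $f_3(A)\simeq f_3(A')$. If $q_{\iota'}\simeq c\,q_\iota$ for some $c\in F^*$, then $Q_{\iota'}\simeq Q_\iota$.
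\end{Lma}

\begin{proof}
Set $f_3=f_3(A)$. By \eqref{trace}, \eqref{split} and (A1), the Witt classes of $\Tr_{L/F}(q_\iota)$ and $\Tr_{L/F}(q_{\iota'})$ agree modulo $I^5(F)$. By Lemma \ref{Lrank}, $q_\iota$ is Witt equivalent to $\lambda (f_3)_L$ for some $\lambda\in L^*$. Hence
\[\langle1,-c\rangle\otimes f_3\otimes\Tr_{L/F}\langle\lambda\rangle\in I^5(F).\]
The last factor has odd dimension, so the $16$-dimensional form $\langle1,-c\rangle\otimes f_3$ lies in $I^5(F)$. It is hyperbolic by the Arason--Pfister theorem. Thus $q_{\iota'}\simeq q_\iota$, and we cancel $\mathfrak n$.
\end{proof}

\subsection{Extensions of Degree Prime to Three}
Let now $(A,\iota)$ and $(A',\iota')$ be pairs with $A$ and $A'$ division algebras. We write $V,Q,N$ and $V',Q',N'$ for their data. An \emph{isomorphism of pairs} is an isomorphism $A\to A'$ that carries $\iota$ to $\iota'$. The next lemma shows that one common value suffices to produce it.

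\begin{Lma}\label{Lvalue}
Assume that $Q\simeq Q'$ and $g_3(A)=g_3(A')$. If there are non-zero $v\in V$ and $v'\in V'$ with $Q(v)=Q'(v')$ and $N(v)=N'(v')$, then the pairs are isomorphic.
\end{Lma}

\begin{proof}
Let $H$ be the subalgebra generated by $L$ and $v$, and $H'$ the one generated by $L$ and $v'$. Both have dimension $9$ by (A3). Identify each of $H\otimes\overline F$ and $H'\otimes\overline F$ with $M_3(\overline F)^+$, so that $L\otimes\overline F$ is the diagonal in the same way for both. Then $v$ is a matrix with zero diagonal, and
\[Q(v)=(v_{23}v_{32},\,v_{31}v_{13},\,v_{12}v_{21}),\qquad N(v)=v_{12}v_{23}v_{31}+v_{21}v_{32}v_{13}.\]
The two terms of $N(v)$ are the roots of $X^2-N(v)X+N_{L/F}(Q(v))$. They are not both zero, since $N(v)\neq0$. The same holds for $v'$, with the same polynomial.

Transposing $v$ or $v'$ if necessary, we may therefore assume that $v_{12}v_{23}v_{31}=v'_{12}v'_{23}v'_{31}\neq0$. After conjugation by a diagonal matrix, these three entries of $v$ and $v'$ coincide. The other three then coincide because $Q(v)=Q'(v')$. Thus there is an isomorphism $H\otimes\overline F\to H'\otimes\overline F$ that is the identity on $L$ and sends $v$ to $v'$. It is unique, hence defined over $F$. By \eqref{trace} and (A1), $A$ and $A'$ have the same invariants, and we conclude with (A4).
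\end{proof}

\begin{Prp}\label{Pdescent}
Assume that $Q\simeq Q'$, and that $A$ and $A'$ become isotopic over a finite extension of degree prime to $3$. Then the pairs are isomorphic over $F$.
\end{Prp}

\begin{proof}
By restriction and corestriction, $g_3(A)=g_3(A')$.

We first show that the pairs become isomorphic over some extension of degree prime to $3$. Let $\Omega$ be the fixed field of a Sylow pro-$3$ subgroup of $\mathrm{Gal}(\overline F/F)$, chosen to contain the given extension. Then $A_\Omega$ is a division algebra, and $A'_\Omega\simeq A_\Omega^{(p)}$ for some $p$. The field $\Omega[p]$ has no quadratic extension, so $p=w^2$ for some $w$, and $U_w:A_\Omega^{(p)}\to A_\Omega$ is an isomorphism. We thus have two embeddings of $L\otimes\Omega$ into $A_\Omega$. By (A3), their images lie in a subalgebra $D^+$. They differ by an inner automorphism of $D$, by the Skolem--Noether theorem, and this automorphism extends to $A_\Omega$. Hence the pairs are isomorphic over $\Omega$, and so over a finite subextension.

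Let $n$ be the least degree, prime to $3$, of an extension $F_n$ over which the pairs are isomorphic, and assume that $n>1$. Write $F_n=F[t]/(f)$. The isomorphism restricts to an $L\otimes F_n$-linear bijection $\phi:V\otimes F_n\to V'\otimes F_n$ that preserves $Q$ and $N$. Set
\[\Lambda=\{(v,v')\in V[t]\times V'[t]\mid v'\bmod f=\phi(v\bmod f)\}.\]
This is an $L$-subspace of codimension $8n$. For $(v,v')\in\Lambda$, both $Q(v)-Q'(v')\in L[t]$ and $N(v)-N'(v')\in F[t]$ are divisible by $f$.

We claim that $\Lambda$ has a non-zero element of degree $d\le n/2$ with $Q(v)=Q'(v')$. For an element with $2d<n$ the equality is automatic, for reasons of degree. If $n$ is odd, such an element exists, since the elements of $V[t]\times V'[t]$ of degree at most $(n-1)/2$ form an $L$-space of dimension $8n+8$. Assume that $n$ is even and that no such element exists. The elements of $\Lambda$ of degree at most $n/2$ form an $L$-space of dimension at least $16$. Taking the coefficient of $t^{n/2}$ maps this space injectively, hence bijectively, to $V\times V'$. As $Q\simeq Q'$, we can choose this coefficient to be a non-zero isotropic vector of $Q\perp-Q'$. Then $Q(v)-Q'(v')$ has degree less than $n$ and therefore vanishes. This proves the claim.

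Choose such an element with $d$ minimal. Its coordinates with respect to an $F$-basis have no common factor, since a common factor would have degree less than $n$, would be prime to $f$, and could be cancelled. Homogenising in degree $d$, we obtain a pair $(v,v')$ that vanishes at no point of $\bP^1_F$, and a binary form $h=N(v)-N'(v')$ of degree $3d$ that is divisible by the homogenisation of $f$.

If $h=0$, let $x$ be any rational point of $\bP^1_F$. Otherwise $h/f$ is a non-zero form of degree $3d-n$, which is prime to $3$, and we let $x$ be a zero of $h/f$ of degree prime to $3$. In both cases the residue field $F(x)$ has degree prime to $3$ and at most $n/2$. Over $F(x)$, the algebras are still division and $L$ is still a field. The values $v(x)$ and $v'(x)$ are not both zero, and they satisfy
\[Q(v(x))=Q'(v'(x)),\qquad N(v(x))=N'(v'(x)).\]
Since the norms are anisotropic, both values are non-zero. By Lemma \ref{Lvalue} the pairs are isomorphic over $F(x)$, which contradicts the minimality of $n$.
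\end{proof}

\section{Isotopes and Torsors over Fields}\label{S3}
To apply Proposition \ref{Pdescent} we need embeddings of $L$ with isometric forms $Q$. We first find them up to isotopy, and then remove the isotopy.

\subsection{Isotopy}
That a cubic field reducing an Albert algebra embeds into an isotope is known; compare \cite{P,Th}. The point of the next proof is to keep track of the form $Q$.

\begin{Prp}\label{Pisotopy}
Let $A$ and $A'$ be Albert $F$-algebras with $f_3(A)\simeq f_3(A')$ that become isotopic over a finite extension of degree prime to $3$. Then they are isotopic.
\end{Prp}

\begin{proof}
We have $g_3(A)=g_3(A')$. By (A2) we may assume that both are division algebras. Choose a cubic subfield $\iota:L\to A$. Then $A_L$ is reduced, hence so is $A'_L$, and by (A2) there is a norm isometry $\psi:A_L\to A'_L$. The element $e'=\psi(\iota(e))$ has rank one, and $q_{e'}\simeq q_\iota$. Define
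\[\iota':L\to A',\qquad a\mapsto(\mathrm{Id}\otimes\Tr_{L/F})(ae').\]
Over $\overline F$ this is the map $(a_1,a_2,a_3)\mapsto\sum a_ie'_i$, where the $e_i'$ are the conjugates of $e'$. As these have rank one, $N'(\iota'(a))=cN_{L/F}(a)$ with $c=N'(\iota'(1))$. Since $\iota'\neq0$ and $N'$ is anisotropic, $c\neq0$.

Let $A''$ be the isotope of $A'$ with unity $\iota'(1)$. Its norm is $c^{-1}N'$. In $A''$ the $e'_i$ have rank one and trace $1$, so they are idempotents. They are orthogonal, because their sum is the unity. Hence $\iota':L\to A''$ is an embedding of algebras, with $\iota'(e)=e'$, and the pair $(A'',\iota')$ has $q_{\iota'}\simeq c^{-1}q_\iota$. Lemma \ref{Lscalar} gives $Q_{\iota'}\simeq Q_\iota$, and Proposition \ref{Pdescent} gives $A\simeq A''$.
\end{proof}

\subsection{A Cayley Transform}
We will transfer embeddings of $L$ from a reduced algebra to a division algebra. The reduced algebra is supplied by the following lemma.

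\begin{Lma}\label{Lcompanion}
Let $A$ be an Albert division algebra containing $L$. There are a reduced Albert algebra $A_0$ containing $L$ and an isomorphism $\Theta:(A_0)_L\to A_L$ that is the identity on $L\otimes L$. The inclusions of $L$ into $A_0$ and $A$ have isometric forms $q$ and $Q$, and $S_{A_0}\simeq S_A$.
\end{Lma}

\begin{proof}
By (A3), we have $A=J(B,\tau,u,\mu)$ with $L\subset H(B,\tau)$ and $\Nrd(u)=1=\mu\tau(\mu)$. Set $A_0=J(B,\tau,u,1)$. The algebra $B\otimes_FL$ is split, so its elements $g$ with $gu\tau(g)=u$ form the unitary group of a hermitian form of rank $3$. Diagonalising this form, we find such a $g$ with $\Nrd(g)=\mu^{-1}$. Then $\Theta(a,z)=(a,zg)$ preserves the norm and the unity. The last assertions follow from \eqref{split} and \eqref{trace}.
\end{proof}

\begin{Prp}\label{Pcayley}
Let $A$ and $A'$ be Albert division algebras containing $L$, with $S_A\simeq S_{A'}$, and let $\iota'$ be the inclusion of $L$ into $A'$. Then there is an embedding $\iota:L\to A$ with $Q_\iota\simeq Q_{\iota'}$.
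\end{Prp}

\begin{proof}
Let $A_0$ and $\Theta$ be as in Lemma \ref{Lcompanion}, and write $A=L\oplus V$ and $A_0=L\oplus V_0$, with forms $Q$ and $Q_0$. The lemma also attaches a reduced algebra to $A'$, which is isomorphic to $A_0$ by (A2). We obtain a second embedding $\iota_0:L\to A_0$, with $q_{\iota_0}\simeq q_{\iota'}$.

Let $\theta$ generate $L$, with minimal polynomial $\chi$. In both $A_L$ and $(A_0)_L$, let $P$ denote the projection onto the Peirce $0$-space of $e$. In $A_L$ this space is
\[(L\otimes L)(1-e)\oplus e\cdot(V\otimes L),\]
and similarly in $(A_0)_L$. After composing $\iota_0$ with an automorphism of $A_0$, we may assume that
\[\iota_0(\theta)-\theta\ \text{ is invertible}\qquad\text{and}\qquad P(\iota_0(e))\neq0.\]
Indeed, these conditions are open on the automorphism. Over $\overline F$ they hold for any automorphism that takes the frame of $\iota_0$ to a cyclic shift of the frame of $L$. Finally, the $F$-points of the connected group $\Aut(A_0)$ are Zariski dense.

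Write
\[w_0=(\iota_0(\theta)-\theta)^{-1}=b+v_0,\qquad b\in L,\ v_0\in V_0.\]
There is a unique $v\in V$ with $e\cdot v=\Theta(e\cdot v_0)$, and it satisfies $Q(v)=Q_0(v_0)$. Set $w=b+v\in A$. This element is non-zero, hence invertible. By construction, $P(w)=\Theta(P(w_0))$. Moreover $w$ and $w_0$ have the same $L$-component, and so do $w^\sharp$ and $w_0^\sharp$.

We use the formulae $w^{-1}=w^\sharp/N(w)$ and $(w^{-1})^\sharp=w/N(w)$. For $a=s1-\theta$, with $s$ an indeterminate, they give
\[N(w)\big(N(a-w^{-1})-N(a)\big)=-T(a^\sharp,w^\sharp)+T(a,w)-1.\]
The right hand side involves only the $L$-components of $w$ and $w^\sharp$, so it is unchanged when $w$ is replaced by $w_0$. For $w_0$ the left hand side vanishes, since $\theta+w_0^{-1}=\iota_0(\theta)$ has characteristic polynomial $\chi$. Hence $\theta+w^{-1}\in A$ has characteristic polynomial $\chi$ too, and we define $\iota$ by
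\[\iota(\theta)=\theta+w^{-1}.\]

It remains to compute $q_\iota$. Let $s_0\in L$ be $\theta$ regarded as a scalar, and now let $a=s_01-\theta\in L\otimes L$. Then $T(a,e)=0$ and $a^\sharp=\chi'(s_0)e$. Applying $\iota$ to the latter equation gives
\[\chi'(s_0)\,\iota(e)=(a-w^{-1})^\sharp=a^\sharp+N(w)^{-1}(w-a\times w^\sharp).\]
In matrix coordinates, $e=\mathrm{diag}(1,0,0)$ and $a=\mathrm{diag}(0,a_2,a_3)$. One reads off that $P(a^\sharp)=0$, and that $P(a\times z)=T(z,e)\,a\times e$ for every $z$. Therefore
\[N(w)\chi'(s_0)\,P(\iota(e))=P(w)-T(w^\sharp,e)\,a\times e.\]
The same formula holds for $\iota_0$ and $w_0$, and $\Theta$ takes its right hand side to the one above. Set $e_0=\Theta(\iota_0(e))$ and $c=N(w_0)/N(w)\in F^*$. We have shown that
\[P(\iota(e))=c\,P(e_0)\neq0.\]

For $y$ in the Peirce $0$-space of $e$ we have $y^\sharp=q_e(y)e$. The form $q_e$ is isotropic by Lemma \ref{Lrank}, so this space is spanned by elements of rank one. The Peirce decomposition is orthogonal for the non-degenerate form $T$. Hence there is a rank one element $y$ in this space with $T(e_0,y)\neq0$, and then $T(\iota(e),y)=c\,T(e_0,y)$. By Lemma \ref{Lrank},
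\[q_\iota\simeq c\,q_{e_0}\simeq c\,q_{\iota_0}\simeq c\,q_{\iota'}.\]
As $S_A\simeq S_{A'}$ implies $f_3(A)\simeq f_3(A')$, we conclude with Lemma \ref{Lscalar}.
\end{proof}

\subsection{Points of Coprime Degrees}
We can now prove the statement over fields on which the main theorem relies.

\begin{Thm}\label{Tfield}
Let $A$ be an Albert algebra over a field $F$ of characteristic zero, and let $E$ be a torsor under one of the groups \eqref{groups}. If $E$ has a point over an extension of odd degree, and a point over an extension of degree prime to $3$, then $E$ is trivial.
\end{Thm}

\begin{proof}
A torsor under $\Sim(N)$ is the scheme of similarities from $N$ to a twisted form $N'$ of $N$. Pick a vector $z$ with $N'(z)\neq0$. By \cite[\S2]{Als}, $N'/N'(z)$ is the norm of an Albert algebra $A'$ with unity $z$. By (A1) and Springer's theorem on odd degree extensions, $f_3(A)\simeq f_3(A')$. Proposition \ref{Pisotopy} then shows that $N$ and $N'$ are similar, so the torsor is trivial.

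Consider next a torsor under $\Isom(N)$. By the previous case it is the scheme of isometries from $N$ to $\lambda N$, for some $\lambda\in F^*$. Over an extension of degree $n$ prime to $3$, the scalar $\lambda$ is a multiplier of $N$, and hence equals $N(p)$ for some $p$. It is thus the multiplier of the similarity $N(p)U_p^{-1}$. This similarity is R-equivalent to $1$, since $p$ ranges over an open subset of an affine space. By (T5), $\lambda^n$ is a multiplier over $F$. So is $\lambda^3$, and therefore so is $\lambda$.

Finally, a torsor under $\Aut(A)$ is the scheme of isomorphisms from $A$ to an Albert algebra $A'$. We have $S_A\simeq S_{A'}$ by Springer's theorem, and $g_3(A)=g_3(A')$. By (A2) we may assume that both are division algebras, and by Proposition \ref{Pisotopy} that $A'=A^{(p)}$. Let $L\subset A$ be a cubic subfield containing $p$. Then $\iota'(a)=p^{-1}a$ defines an embedding $L\to A'$. Proposition \ref{Pcayley} provides an embedding $\iota:L\to A$ with $Q_\iota\simeq Q_{\iota'}$, and Proposition \ref{Pdescent} gives $A\simeq A'$.
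\end{proof}

\section{Alterations and \'Etale Multisections}\label{S4}
In this section $R$ is a regular local ring of dimension $d$, with residue field $k$ and fraction field $K$. Our aim is the following.

\begin{Thm}\label{Tmulti}
Let $X$ be a smooth projective $R$-scheme with $X(K)\neq\emptyset$, and let $U\subset X$ be an open subscheme that is dense in the closed fibre. For every prime $\ell$ invertible in $R$, there is a finite \'etale $R$-algebra $R'$ of degree prime to $\ell$ with $U(R')\neq\emptyset$.
\end{Thm}

We may assume that $X$ is connected. The proof makes use of the following class of schemes.

\begin{Def}
A projective $R$-scheme $Z$, together with an $R$-morphism $Z\to X$, is \emph{admissible} if its local rings at closed points are complete intersections of dimension $d$. We set $\delta(Z)=\dim Z_k$ and $\deg Z=\dim_K\cO(Z_K)$.
\end{Def}

\begin{Lma}\label{Lresidual}
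Assume that $k$ is infinite, and let $Z$ be admissible and non-empty. Then there is an admissible $Z'$ with
\[\deg Z'\equiv-\deg Z\pmod\ell\qquad\text{and}\qquad\delta(Z')\le\max(\delta(Z)-1,0).\]
If $\delta(Z)=0$, then $Z'$ can be chosen to be finite \'etale over $R$ and to map into $U$.
\end{Lma}

\begin{proof}
Embed $Z$ over $X$ into $Y=X\times_R\bP^r_R$ for some $r\geq1$, and let $c$ be the relative dimension of $Y$ over $R$. The local rings of $Y$ at closed points are regular of dimension $d+c$. Hence $Z\to Y$ is a regular immersion of codimension $c$, and in particular $Z_K$ is finite.

Let $\pi:\widetilde Y\to Y$ be the blow-up along $Z$. Its exceptional divisor $D$ is a $\bP^{c-1}$-bundle over $Z$. Locally, $\widetilde Y$ is cut out of $Y\times\mathbb A^{c-1}$ by a regular sequence of length $c-1$. So its local rings at closed points are complete intersections of dimension $d+c$. Fix a very ample $\cO(1)$ on $Y$, and a multiple $m$ of $\ell$ so large that $\pi^*\cO(m)(-D)$ is very ample. Use the latter to embed $\widetilde Y$ into a projective space over $R$.

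We successively choose hyperplanes $h_1,\dots,h_c$ over $R$ whose reductions to $k$ are general, and set $Z'=\widetilde Y\cap h_1\cap\dots\cap h_c$. Every irreducible component of $\widetilde Y\cap h_1\cap\dots\cap h_{i-1}$ is proper over $R$, so it has a point in the closed fibre, and a general $h_i$ avoids these finitely many points. Since $\widetilde Y$ is Cohen--Macaulay, the $h_i$ form a regular sequence along $Z'$. Thus $Z'$, with its morphism to $X$, is admissible.

The scheme $D_k$ has dimension $\delta(Z)+c-1$. Hence $Z'_k\cap D_k$ has dimension at most $\delta(Z)-1$, and is empty if $\delta(Z)=0$. The complement of $D_k$ in $\widetilde Y_k$ is $(Y\setminus Z)_k$. It is smooth of dimension $c$, and the part of it lying over $X\setminus U$ has dimension less than $c$. By Bertini's theorem, $Z'_k\setminus D_k$ is \'etale over $k$ and maps into $U$. This gives the bound on $\delta(Z')$.

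If $\delta(Z)=0$, then by properness $Z'$ is disjoint from $D$ and maps into $U$. It is cut out by $c$ equations in the smooth scheme $Y\setminus Z$, and its closed fibre is \'etale. It is therefore finite \'etale over $R$.

We compute the degree on the generic fibre. Let $\eta$ be the class of $\pi^*\cO(1)$. Since $Z_K$ is finite and regularly embedded, we have $\eta\cdot D=0$ and $(-D)^c=-\deg Z$; see \cite[\S4.2]{Fu}. Hence
\[\deg Z'=(m\eta-D)^c=m^c\eta^c-\deg Z\equiv-\deg Z\pmod\ell.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmulti}]
The given $K$-point is defined over $R[1/f]$ for some $f\neq0$. By (T3), the data $X$, $U$, $f$ and this point descend along a local homomorphism from a regular local ring that is essentially of finite type over $\Z[1/\ell]$. We may therefore assume that $R$ is such a ring.

Spread out the closure of the $K$-point in $X$, apply (T4), and localise again. This gives a regular integral scheme $Z$, projective and generically finite over $R$ of degree prime to $\ell$, with a morphism to $X$. By the dimension formula, $Z$ is admissible.

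If $k$ is infinite, repeated use of Lemma \ref{Lresidual} reduces $\delta(Z)$ to $0$ and keeps the degree prime to $\ell$. One more application gives the required $\Spec(R')$. If $k$ is finite, we apply this argument over the union of an infinite tower of finite \'etale local extensions of $R$ of degrees prime to $\ell$. This union is a regular local ring with infinite residue field, and $Z$ stays admissible over it. The resulting multisection is defined over a finite stage of the tower.
\end{proof}

\section{Generically Trivial Torsors}\label{S5}
We begin by extending Theorem \ref{Tfield} to local rings. No regularity is needed here, and there is no restriction on the characteristic.

\begin{Thm}\label{Tlocal}
Let $R$ be any local ring, let $A$ be an Albert $R$-algebra, and let $E$ be a torsor under one of the groups \eqref{groups}. Assume that for $i=2$ and $i=3$ there is a finite \'etale $R$-algebra $R_i$, of degree $n_i$ prime to $i$, with $E(R_i)\neq\emptyset$. Then $E$ is trivial.
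\end{Thm}

\begin{proof}
We show that the whole situation comes from a smooth $\Z$-scheme. Let $A^s$ be the split Albert algebra over $\Z$, and let $G^s\subset\bGL_{27}$ be the group in \eqref{groups} for $A^s$ that corresponds to the group acting on $E$. The algebra $A$ is given by an $\Aut(A^s)$-torsor, which induces a $G^s$-torsor $E_1$. Then $E$ is the scheme of isomorphisms from $E_1$ to a second $G^s$-torsor $E_2$. The algebra $R_i$ is given by a torsor under the symmetric group $\mathfrak S_{n_i}\subset\bGL_{n_i}$.

For each of these four groups $H\subset\bGL_n$, the quotient $\bGL_n/H$ is a smooth affine $\Z$-scheme; see \cite[6.12]{CTS} for the reductive ones. Since $R$ is local, every $H$-torsor over $R$ is a pullback of $\bGL_n\to\bGL_n/H$. Let $M_0$ be the product of the four quotients. It carries an Albert algebra $\mathcal A$, a torsor $\mathcal E$, and finite \'etale covers $M_2$ and $M_3$, of which $A$, $E$, $R_2$ and $R_3$ are pullbacks. The product of Weil restrictions
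\[M=\mathrm{Res}_{M_2/M_0}(\mathcal E_{M_2})\times_{M_0}\mathrm{Res}_{M_3/M_0}(\mathcal E_{M_3})\]
is affine and smooth over $M_0$. The two given points of $E$ define a morphism $\Spec(R)\to M$.

Let $R_0$ be the local ring of $M$ at the image of the closed point, and let $F$ be its fraction field, which has characteristic zero. By construction, $\mathcal E_F$ has points over \'etale $F$-algebras of degrees $n_2$ and $n_3$. It thus has points over field extensions of degrees prime to $2$ and to $3$. By Theorem \ref{Tfield}, $\mathcal E_F$ is trivial, and by (T1) so is $\mathcal E_{R_0}$. Since $E$ is a pullback of $\mathcal E_{R_0}$, the proof is complete.
\end{proof}

We arrive at the main result.

\begin{Thm}\label{Tmain}
Let $R$ be a regular local ring in which $6$ is invertible, with fraction field $K$. Let $A$ be an Albert $R$-algebra with norm $N$, and let $G$ be $\Aut(A)$, $\Isom(N)$ or $\Sim(N)$. Then every $G$-torsor that is trivial over $K$ is trivial. In particular, the Grothendieck--Serre conjecture holds for all $R$-groups of type $\mathrm F_4$.
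\end{Thm}

\begin{proof}
Let $E$ be such a torsor. By (T2), it is a fibrewise dense open subscheme of a smooth projective $R$-scheme, and the latter has a $K$-point. Apply Theorem \ref{Tmulti} with $U=E$, for $\ell=2$ and for $\ell=3$. This shows that $E$ satisfies the hypothesis of Theorem \ref{Tlocal}.
\end{proof}

\begin{Cor}\label{Cmain}
Let $R$ and $K$ be as in the theorem, and let $A$ and $A'$ be Albert $R$-algebras with norms $N$ and $N'$.
\begin{enumerate}
\item $A$ and $A'$ are isomorphic if and only if $A_K$ and $A'_K$ are.
\item $A$ and $A'$ are isotopic if and only if $A_K$ and $A'_K$ are.
\item $N$ and $N'$ are isometric if and only if $N_K$ and $N'_K$ are.
\item A unit of $R$ that is a norm from $A_K$ is a norm from $A$.
\end{enumerate}
\end{Cor}

\begin{proof}
For the first three claims, apply the theorem to the schemes of isomorphisms, of norm similarities and of norm isometries. For the last, let $\lambda=N(p)$ with $p\in A_K$. The similarity $N(p)U_p^{-1}$ shows that $N$ and $\lambda N$ are isometric over $K$. By the theorem they are isometric over $R$, so $N$ represents $\lambda$.
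\end{proof}

Thus two Albert algebras over a regular integral $\Z[1/6]$-scheme are isomorphic at the generic point if and only if they are isomorphic locally for the Zariski topology. Over such a base, any failure of an Albert algebra to be determined by its generic fibre, like that found in \cite{Als}, is global.

\begin{Rk}\label{Rscope}
The invertibility of $6$ is used only to apply Theorem \ref{Tmulti}, where it is needed for Gabber's theorem. If the residue characteristic is $2$ or $3$, the same proof applies to any torsor whose compactification receives an admissible scheme of degree prime to that characteristic. A projective resolution of singularities of the closure of a generic section would be one. We do not prove that such a scheme exists, so Theorem \ref{Tmain} is not established here for ramified rings of these two residue characteristics. Nor do we settle the conjecture for general reductive groups, for which we have no substitute for Theorem \ref{Tfield}.
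\end{Rk}

\end{document}
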